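\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.35cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\Res}{\mathcal R}
\newcommand{\Sc}{\mathcal S}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Blow-up for the forced semigeostrophic equations]{Finite Time Blow-up for the Forced Semigeostrophic Equations with Nearly Constant Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

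\begin{document}

\begin{abstract}
We construct a smooth solution of the three-dimensional semigeostrophic equations, in their optimal transport formulation, which starts from rest, is driven by an arbitrarily small H\"older continuous source, and becomes singular at an interior point in finite time. The density stays as close to one as we please. At the singular time it is discontinuous, and the transport potential leaves \(W^{2,p}\) for large \(p\). No such source can produce a singularity if the Monge--Amp\`ere equation is replaced by its linearization. The new ingredients are a cycle that turns a thin sheet of density into a chain of eccentric sections, which speeds up the next cycle, and a volume estimate showing that the sheet hardly acts on itself in the process.
\end{abstract}

\maketitle

\section{Introduction}

Let \(X=(x,y,z)\in\R^3\) and \(JX=(-y,x,0)\). In dual variables, the semigeostrophic equations with a source \(F\) are
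\begin{equation}\label{SG}
 \partial_t\rho+J(X-D\psi)\cdot D\rho=F,\qquad
 \det D^2\psi=\rho,\qquad \psi(t,\cdot)\ \text{convex}.
\end{equation}
At each time, \(D\psi\) is the optimal map from \(\rho\) to the Lebesgue measure of a flat torus or of a bounded convex domain. The state of rest is \(\psi=\frac12|X|^2\), \(\rho=1\).

For \(F=0\), global weak solutions were constructed by Benamou--Brenier \cite{BB}. They were carried back to physical space by Cullen--Feldman \cite{CF} and by Ambrosio--Colombo--De Philippis--Figalli \cite{ACDF}, the latter through the \(W^{2,1}\) estimate of \cite{DF}. Loeper \cite{Loeper} proved that positive Dini continuous data on the torus give a classical solution for a short time. Whether classical solutions exist for all time is a well-known open question; see \cite{FigalliSG,FJM}, and \cite{Arm,CGLWZ,MS} for recent work on the system. Fronts that form at a rigid boundary have been studied since Hoskins--Bretherton \cite{HB}. Our concern is the interior, where the density is bounded above and below.

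The question belongs to the regularity theory of optimal transport. If the density is continuous, the potential lies in \(W^{2,p}\) for every finite \(p\). This is due to Caffarelli \cite{Caf} in the interior. Up to the boundary of arbitrary convex domains it was proved by Chen--Li--Wang \cite{CLW}, after work of Savin--Yu \cite{SY}, Chen--Liu--Wang \cite{CLiuW} and Collins--Tong \cite{CT}. If the density is merely bounded above and below, the conclusion fails, by the examples of Wang \cite{Wang}. One therefore needs to know whether \eqref{SG} preserves continuity.

It does when \(\det D^2\psi\) is replaced by its linearization \(\Delta\psi-2\), which gives the quasigeostrophic equations and, for solutions independent of \(z\), the planar Euler equations. There a bounded density generates a log-Lipschitz velocity and a H\"older flow \cite{Yud}. Hence, for H\"older data and any H\"older source, \(\rho\) stays H\"older continuous and \(D^2\psi\) stays bounded on every finite time interval. Figalli--Jhaveri--Mooney \cite{FJM} showed that the elliptic estimates behind this argument fail for the Monge--Amp\`ere equation. We show that the conclusion fails as well.

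\begin{theorem}\label{main}
For every \(\varepsilon>0\) there are \(\beta\in(0,1)\), \(p<\infty\), \(t_*<\infty\), and a solution \((\rho,\psi,F)\) of \eqref{SG} on \([0,t_*]\times\R^3\), smooth with \(D^2\psi>0\) away from the point \((t_*,0)\), such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(\psi=\frac12|X|^2\) if \(t=0\) or \(|X|\ge1\), and \(|\rho-1|\le\varepsilon\);
\item \(\|F\|_{C^{\beta}([0,t_*]\times\R^3)}\le\varepsilon\);
\item \(\rho(t_*,\cdot)\) has no limit at the origin, \(\psi(t_*,\cdot)\notin W^{2,p}(B_1)\), and
\[
 \|D^2\psi(t,\cdot)\|_{L^p(B_1)}\longrightarrow\infty\qquad\text{as }t\uparrow t_*.
\]
\end{enumerate}
\end{theorem}

The solution is at rest outside a ball, which can be made small by scaling. So the theorem holds on every flat three-torus and in every bounded convex domain of \(\R^3\). On the torus it is the only smooth solution with these data, by Gronwall's inequality for the \(L^2\) distance between two densities. To our knowledge this is the first interior singularity for \eqref{SG} with density bounded above and below, with or without a source.

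The theorem does not settle the unforced problem or the two-dimensional one. The source is smooth before time \(t_*\), but we control it up to \(t_*\) only in \(C^\beta\), with a small exponent depending on \(\varepsilon\).

The mechanism is a scaling that has no linear counterpart. If \(D^2\psi=\diag(1,E,E^{-1})\) in some region, then \(\rho=1\) there, but in normalized coordinates the evolution runs \(\sqrt E\) times faster. Nested sections as in Wang's examples make \(E\) a negative power of the size of the region. Three obstacles stand between this remark and a singularity. The sections need oscillations of fixed amplitude at small scales, which a H\"older source cannot supply, so these must be brought in by the flow. Such oscillations generate a velocity much larger than any the source can induce. And each step has to leave behind the material for the next one.

We proceed in five steps.
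\begin{itemize}[leftmargin=2.2em]
\item[(i)] \emph{Weak controls.} In normalized coordinates the ambient flow is a shear. A perturbation of \(\psi\) of size \(T^{-2}\) turns it into a strain or a rotation of rate \(T^{-1}\). With \(T=E^{1/3}\), both the source and the time needed are negative powers of \(E\) in the original units.

\item[(ii)] \emph{Thin sheets.} The oscillation is stored in a thin sheet, which follows such flows up to a small error. In particular it can be made thinner.

\item[(iii)] \emph{Writing a pattern.} We tilt the sheet until it is almost horizontal and displace it by a prescribed function \(\xi\) of two variables, at the scale of its thickness. A linear flow then turns the displaced part into a long tube, whose cross-section carries any density we choose.

\item[(iv)] \emph{A volume estimate.} During this flow we solve the Monge--Amp\`ere equation exactly. If the pattern has height one and horizontal area about \(\Gamma\), its potential is of order about \(\Gamma^{2/3}\), whatever its shape. A potential of order \(\Gamma\) would be needed to deform it.

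\item[(v)] \emph{Iteration.} The cross-section is chosen to be a chain of sections with a new sheet at its center. This replaces \(E\) by \(E^2\), and infinitely many cycles take a finite time.
\end{itemize}

The strategy of building a singularity from infinitely many approximate solutions, each driving the next, and placing the errors in the force is due to C\'ordoba and Mart\'{\i}nez-Zoroa \cite{CM1,CM2}, who treated the Euler and porous media equations. Their constructions amplify small oscillations. Here the amplitude cannot grow, and the gain comes from the shape of the sections. The static chain in Lemma~\ref{chain} is a variant of the examples in \cite{Wang,FJM}.

Section~\ref{secprelim} fixes notation and collects known estimates. Section~\ref{secelliptic} treats the Monge--Amp\`ere equation near a flat sheet, and Section~\ref{secsheets} the motion of thin sheets. The cycle is completed in Section~\ref{secamplify} and iterated in Section~\ref{secproof}.

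\section{Preliminaries}\label{secprelim}

Write \(\{h,g\}=h_yg_x-h_xg_y\). The flow with Hamiltonian \(h\) is \(\dot x=h_y\), \(\dot y=-h_x\), \(\dot z=0\). For \(E\ge1\) and a function \(\psi(s,X)\), define the residual
\[
 \Res_E[\psi]=\partial_s\rho+\Bigl\{\psi-\frac{x^2}2-\frac{y^2}{2E},\,\rho\Bigr\},
 \qquad \rho=\det D^2\psi .
\]
Then \eqref{SG} reads \(\Res_1[\psi]=F\). We shall construct \(\psi\) and define \(F\) by this formula. For \(r>0\) and \(\kappa\ge1\), put
\[
 \Sc_{r,\kappa}\psi(s,X)=r^{-2}\psi\bigl(\kappa^{-1/2}s,\ rx,\ r\kappa^{-1/2}y,\ r\kappa^{1/2}z\bigr).
\]
At corresponding points \(\psi\) and \(\Sc_{r,\kappa}\psi\) have the same Hessian determinant, and
\begin{equation}\label{scaling}
 \Res_{\kappa E}[\Sc_{r,\kappa}\psi]=\kappa^{-1/2}\,\Res_E[\psi].
\end{equation}

Fix an even \(\chi\in C_c^\infty(-1,1)\) with \(0\le\chi\le1\) and \(\chi=1\) on \([-\frac12,\frac12]\). Fix a smooth nondecreasing \(\vartheta\) that equals \(0\) near \((-\infty,0]\) and \(1\) near \([1,\infty)\). Fix \(\varphi\in C_c^\infty(\R)\) with
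\[
 \varphi(a)=a-\sin a\quad\text{for }|a|\le2,\qquad |\varphi''|\le1\quad\text{on }\R .
\]
The \emph{flat sheet} of amplitude \(\alpha\) and thickness \(w\) is
\[
 \Sigma_{\alpha,w}(X)=\tfrac12|X|^2+\alpha w^2\varphi(y/w).
\]
Its density is \(1+\alpha\varphi''(y/w)\), and \(\Res_E[\Sigma_{\alpha,w}]=0\) for every \(E\).

A constant is \emph{absolute} if it depends only on \(\chi,\vartheta,\varphi\). Parameters are chosen in the following order: a small absolute \(\eta>0\); then a small \(\alpha_0\le\varepsilon/3\), depending on \(\eta\); then a number \(\lambda>1\) close to one, depending on \(\alpha_0\). Throughout,
\[
 \alpha\in[\alpha_0/2,\alpha_0],\qquad T=E^{1/3},\qquad \mu=1-E^{-1},
\]
and \(E\) is an integer power of \(\lambda\) that is large in terms of \(\varepsilon\). A quantity is \emph{tame} if it is at most \(E^C\), where \(C\) may depend on \(\varepsilon\) but not on \(E\) or \(\alpha\). In an exponent of the form \(C\eta\), the constant \(C\) is always absolute.

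\begin{definition}\label{defmove}
A \emph{move with data \((E,\alpha,w)\)} is a function \(\psi\) on \([0,E]\times\R^3\), all of whose \(X\)-derivatives are continuous, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item \(\psi=\Sigma_{\alpha,w}\) if \(s\le1\) or \(|X|\ge2E\);
\item \(D^2\psi>0\) and \(|\det D^2\psi-1|\le2\alpha_0\);
\item \(s\mapsto\psi-\frac12|X|^2\) is bounded and Lipschitz with values in \(C^4(\R^3)\), with tame norm;
\item \(|\Res_E[\psi]|\le CT^{-2}\) for almost every \(s\), with \(C\) absolute.
\end{enumerate}
The move \emph{ends at \((E',\alpha',w')\)} if there is \(r>0\), with \(1/r\) tame, such that \(\Sc_{r,E'/E}\psi\) equals \(\Sigma_{\alpha',w'}\) plus a function of time on \(B_{3E'}\), at all times corresponding to \(s\ge\frac12E^{2/5}\). We also require that this ball correspond to a subset of \(B_1\).
\end{definition}

The section of a convex function \(u\) with center \(X_0\) and height \(h\) is
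\[
 S_h=\{X:u(X)<u(X_0)+Du(X_0)\cdot(X-X_0)+h\}.
\]
We call it normalized if it lies between concentric balls of radii \(1\) and \(3\). By John's lemma, a bounded section can be normalized by an affine change of variables and a multiplication of \(u\) that together preserve \(\det D^2u\). The following results are known.

\begin{proposition}\label{known}
Given \(\eta>0\), let \(\alpha_0\) be sufficiently small. Let \(u\) be smooth and convex near the closure of a normalized section \(S_{h_0}\) with center \(X_0\), and assume \(|\det D^2u-1|\le2\alpha_0\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(\cite{Caf}; see also \cite[Chapter~4]{FigalliBook})} For \(0<h\le1\),
\[
 B_{c_\eta h^{1/2+\eta}}(X_0)\subset S_{hh_0}\subset B_{C_\eta h^{1/2-\eta}}(X_0).
\]
\item \textup{(\cite{Caf})} The \(C^{1/2}\) norm of \(D^2u\) in \(S_{h_0/2}\) is bounded in terms of the Lipschitz norm of \(\det D^2u\) in \(S_{h_0}\).
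\item \textup{(\cite[Theorem~4.5]{GN})} If \(V\) is smooth and \(\cof D^2u:D^2V=0\) in \(S_{h_0}\), then \(|DV(X_0)|\le C\sup_{S_{h_0}}|V|\).
\end{enumerate}
\end{proposition}

We need two standard lemmas. The first says that Schauder estimates lose only powers.

\begin{lemma}\label{schauder}
Let \(H\ge2\). The following hold with an absolute \(C\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item If \(H^{-1}\le D^2u\le H\), \(|\det D^2u-1|\le2\alpha_0\) and \(\|\det D^2u\|_{C^4}\le H\) in \(B_1\), then \(\|D^2u\|_{C^{3,1/2}(B_{1/2})}\le H^C\).
\item If \(H^{-1}\le U\le H\), \(\|U\|_{C^{3,1/2}}\le H\) and \(U:D^2V=h\) in \(B_1\), then
\[
 \|V\|_{C^5(B_{1/2})}\le H^C\bigl(\|V\|_{L^\infty(B_1)}+\|h\|_{C^4(B_1)}\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), normalize the section of height \(H^{-10}\) at a point of \(B_{1/2}\). The right-hand side then has bounded \(C^4\) norm, so Proposition~\ref{known}(ii) and Schauder theory apply with absolute constants. For (ii), make \(U\) the identity at the given point and rescale a ball of radius \(H^{-10}\) to unit size. In both cases, undoing the change of variables costs a power of \(H\).
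\end{proof}

If \(u_0,u_1\) are smooth and convex, their difference satisfies
\begin{equation}\label{difference}
 U:D^2(u_1-u_0)=\det D^2u_1-\det D^2u_0,\qquad
 U=\int_0^1\cof D^2\bigl((1-\theta)u_0+\theta u_1\bigr)\dd\theta .
\end{equation}
The matrix \(U\) is divergence free. Since \(\cof\) is monotone on nonnegative matrices, \(U\ge\frac13\cof D^2u_0\).

\begin{lemma}\label{volume}
Let \(U\ge\kappa I\) be symmetric and divergence free, with \(\kappa>0\), and let \(U:D^2V=h\). Assume that \(V\) is smooth and either vanishes on the boundary of a ball or is defined on \(\R^3\) and tends to zero at infinity. Then
\[
 \|V\|_\infty\le C\kappa^{-1}\|h\|_\infty\,|\spt h|^{2/3}.
\]
\end{lemma}

\begin{proof}
For \(k>0\) let \(n(k)=|\{V>k\}\cap\spt h|\). Testing with \((V-k)_+\) and using Sobolev's inequality gives, for \(k'>k\),
\[
 (k'-k)\,n(k')^{1/6}\le\|(V-k)_+\|_{L^6}\le C\kappa^{-1}\|h\|_\infty\,n(k)^{5/6}.
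\]
By Stampacchia's iteration \cite{Stamp}, \(n(k)=0\) when \(k\) exceeds the asserted bound, and then \((V-k)_+=0\). The same applies to \(-V\).
\end{proof}

\section{Perturbations of a flat sheet}\label{secelliptic}

In this section \(\Sigma=\Sigma_{\alpha,1}\). For large \(\Lambda\), let \(\mathcal G_\Lambda\) be the convex set of \(g\in C_c^\infty(B_\Lambda)\) with \(\|g\|_{C^4}<\Lambda\) and \(\sup|\alpha\varphi''(y)+g|<2\alpha_0\).

\begin{proposition}\label{elliptic}
For each \(g\in\mathcal G_\Lambda\) there is a unique smooth \(v=v[g]\), tending to zero at infinity, such that \(\Sigma+v\) is convex and
\[
 \det D^2(\Sigma+v)=1+\alpha\varphi''(y)+g\qquad\text{in }\R^3.
\]
It satisfies
\begin{equation}\label{hessian}
 \Lambda^{-C\eta}\le D^2(\Sigma+v)\le\Lambda^{C\eta}.
\end{equation}
Moreover, let \(g_0,g_1\in\mathcal G_\Lambda\), \(h=g_1-g_0\) and \(V=v[g_1]-v[g_0]\). Then, for every \(r>0\) and with \(C\) absolute,
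\begin{align}
 \|V\|_\infty&\le\Lambda^{C\eta}\|h\|_\infty|\spt h|^{2/3},\label{supbound}\\
 |D^kV(X)|&\le\Lambda^C\|h\|_{C^4}(1+|X|)^{-3/4},\qquad 0\le k\le5,\label{decay}\\
 \osc_{B_r}V&\le\Lambda^{C\eta}\sum_{j\ge0}2^{-j}\|h\|_{L^\infty(B_{2^{j+2}r})}\,
 |\spt h\cap B_{2^{j+2}r}|^{2/3}.\label{oscbound}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: existence.}
For large \(R\), let \(u_R\) be the smooth convex solution of the equation in \(B_R\) with boundary values \(\Sigma\) \cite{CNS}. Lemma~\ref{volume}, applied to \eqref{difference} with \(u_0=\Sigma\), gives \(|u_R-\Sigma|\le C\Lambda^2\).

We use barriers at infinity, as in \cite{CL}. Since \(\Delta|X|^{-3/4}=-\frac3{16}|X|^{-11/4}\), there is an absolute \(\delta_0>0\) such that
\begin{equation}\label{barrier}
 U:D^2|X|^{-3/4}<0\qquad\text{whenever }|U-I|\le\delta_0 .
\end{equation}
If \(C'\) is large and \(\alpha_0\) is small, the functions \(\Sigma\pm C\Lambda^2(C'\Lambda/|X|)^{3/4}\) are therefore a convex supersolution and a convex subsolution outside \(B_{C'\Lambda}\). By comparison,
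\begin{equation}\label{firstdecay}
 |u_R-\Sigma|\le\Lambda^C(1+|X|)^{-3/4}.
\end{equation}

Fix \(X_0\) and take \(R\) large. Since \(|u_R-\frac12|X|^2|\le C\Lambda^2\), the section at \(X_0\) whose height \(h_0\) is a large multiple of \(\Lambda^2\) is comparable to a ball of radius \(\Lambda\). By Proposition~\ref{known}(i), the section of height \(\Lambda^{-6}h_0\) has diameter at most \(\Lambda^{-1}\) and eccentricity at most \(\Lambda^{C\eta}\). After it is normalized, the right-hand side has bounded Lipschitz norm. Proposition~\ref{known}(ii) now gives \eqref{hessian} for \(u_R\) at \(X_0\). By Lemma~\ref{schauder}(i) we may let \(R\to\infty\) along a sequence, and the limit is smooth by Schauder theory.

\smallskip
\noindent\emph{Step 2: differences.}
Uniqueness and \eqref{supbound} follow from \eqref{difference}, \eqref{hessian} and Lemma~\ref{volume}. Note that \(v[0]=0\). By \eqref{firstdecay} and Lemma~\ref{schauder}, \(|D^2v[g_i]|\le\Lambda^C(1+|X|)^{-3/4}\). Hence, outside a ball of radius \(\Lambda^C\), the matrix \(U\) in the equation for \(V\) is within \(\delta_0\) of \(I\), and \(h=0\). By \eqref{barrier}, \(|V|\le\|V\|_\infty(\Lambda^C/|X|)^{3/4}\) there. Together with \eqref{supbound} and Lemma~\ref{schauder}, this proves \eqref{decay}.

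\smallskip
\noindent\emph{Step 3: the oscillation.}
Put \(g_\theta=g_0+\theta h\) and \(u=\Sigma+v[g_\theta]\). Split \(h=\sum_jh_j\) by a smooth partition of unity, with \(h_0\) supported in \(B_{4r}\) and \(h_j\) in \(B_{2^{j+2}r}\setminus B_{2^jr}\) for \(j\ge1\). The sum is finite. By \eqref{decay}, the difference quotients of \(\tau\mapsto v[g_\theta+\tau h_j]\) at \(\tau=0\) converge to the unique decaying solution \(V_j\) of
\[
 \cof D^2u:D^2V_j=h_j .
\]
In the same way \(\partial_\theta v[g_\theta]\) exists, and it equals \(\sum_jV_j\). Lemma~\ref{volume} gives \(\|V_j\|_\infty\le\Lambda^{C\eta}\|h_j\|_\infty|\spt h_j|^{2/3}\).

Let \(j\ge1\) and \(X_0\in B_r\). By \eqref{hessian}, some section of \(u\) at \(X_0\) lies in \(B_{2^jr}\) and contains the ball of radius \(\Lambda^{-C\eta}2^jr\) about \(X_0\). Proposition~\ref{known}(iii) yields \(|DV_j(X_0)|\le\Lambda^{C\eta}(2^jr)^{-1}\|V_j\|_\infty\). Summing in \(j\) and integrating in \(\theta\), we obtain \eqref{oscbound}.
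\end{proof}

\section{Transport of thin sheets}\label{secsheets}

The potential \(\frac12|X|^2\) generates, through \(\Res_E\), the shear with Hamiltonian \(\frac\mu2y^2\). We perturb it by a small \(K\) and let the sheet follow the resulting flow.

\begin{lemma}\label{sheet}
Let \(\Theta\ge E\) be tame. Let \(K\) be smooth and supported in \([1,T\log\Theta]\times B_1\), with space-time derivatives of each order \(k\ge0\) bounded by \(C_kT^{-2}\). Let \(A\) solve
\[
 \partial_sA+\{\tfrac\mu2y^2+K,A\}=0,\qquad A(0,X)=y,
\]
and put \(Q=I+D^2K\). There is \(C_0\), depending only on the \(C_k\), with the following properties. The flow maps between any two times in \([0,E]\) have Lipschitz constant at most \(\Theta^{C_0/3}\). If \(w\le\Theta^{-C_0}\) and \(1/w\) is tame, then
\begin{equation}\label{ansatz}
 \psi=\tfrac12|X|^2+K+\frac{\alpha w^2\varphi(A/w)}{Q^{-1}DA\cdot DA}
\end{equation}
is a move with data \((E,\alpha,w)\).
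\end{lemma}

\begin{proof}
In the norm \(T^{-1}|\delta x|+|\delta y|+|\delta z|\), the linearized flow grows at rate at most \(C/T\). After time \(T\log\Theta\) the flow is a linear shear. This gives the Lipschitz bound \(\Theta^C\). By variation of constants, higher derivatives of the flow are bounded by powers of \(\Theta\). So are \(|DA|^{-1}\) and the derivatives of \(A\) on \(B_{3E}\).

A trajectory that has met \(B_1\) stays in \(B_{E+3}\) until time \(E\). Hence \(A=y\) outside this ball, which proves (a) in Definition~\ref{defmove}. Property (c) is clear. Differentiating \eqref{ansatz} twice gives
\[
 D^2\psi=Q+\alpha\varphi''(A/w)\frac{DA\otimes DA}{Q^{-1}DA\cdot DA}+O(w\Theta^C),
\]
and
\[
 \rho=\det Q\,\bigl(1+\alpha\varphi''(A/w)\bigr)+w\,e(s,X,A/w),
\]
where \(e\) is bounded by \(\Theta^C\) in \(C^1\) as a function of its three arguments. This proves (b).

The operator \(\partial_s+\{\frac\mu2y^2+K,\cdot\}\) annihilates \(A\), so it maps \(\rho\) to \(O(T^{-2})+O(w\Theta^C)\). The rest of \(\Res_E[\psi]\) is the bracket of the last term of \eqref{ansatz} with \(\rho\). It is \(O(w\Theta^C)\), because the term in which both derivatives fall on \(A/w\) is a multiple of \(\{A,A\}=0\). This proves (d).
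\end{proof}

\begin{proposition}\label{thinning}
There is an absolute integer \(j_0\ge1\) such that, if \(w\le E^{-j_0}\) and \(1/w\) is tame, some move with data \((E,\alpha,w)\) ends at \((E,\alpha,w/E)\).
\end{proposition}

\begin{proof}
Take \(\sigma\in C_c^\infty(1,5T\log E)\) with \(\sigma\ge0\), \(|\sigma^{(k)}|\le C_kT^{-1-k}\) and \(\int\sigma=\log(15E^2)\). Put
\[
 Y(s,x)=\mu^{-1}\sigma(s)\,x\chi(2x),\qquad
 K=-\Bigl(\int_{-\infty}^x\partial_sY\dd x'+\frac\mu2Y^2\Bigr)\chi(2y)\chi(2z).
\]
Since \(Y\) is odd in \(x\), the function \(K\) is supported in \(B_1\). Apply Lemma~\ref{sheet} with \(\Theta=E^5\), taking \(j_0\ge5C_0\).

For \(|z|\le\frac14\), the graph \(y=Y(s,x)\) moves with the flow, since on it \(\dot x=\mu Y\) and \(\dot y=\partial_sY+\mu YY_x\). In the cube \([-\frac14,\frac14]^3\) the flow is linear, and it conserves
\[
 \exp\Bigl(\int_0^s\sigma\Bigr)\,\bigl(y-\mu^{-1}\sigma(s)x\bigr).
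\]
Let \(s\ge5T\log E\), so that the graph is again \(y=0\). Suppose that \(X\in B_{1/5}\) and that \(A/w\) or \(15E^2y/w\) lies in \(\spt\varphi\). Then \(|y|\le Cw\Theta^{C_0/3}\). The backward trajectory of \(X\) thus stays within \(Cw\Theta^{2C_0/3}\) of that of \((x,0,z)\), along which \(|x|\le\frac15\) and \(|y|\le C/T\). So it stays in the cube, and \(A=15E^2y\) near \(X\). It follows that \(\psi=\Sigma_{\alpha,w/(15E^2)}\) on \(B_{1/5}\). Now take \(r=1/(15E)\).
\end{proof}

Weak controls also produce all large horizontal linear maps.

\begin{lemma}\label{control}
Let \(P\in SL_2(\R)\) with \(|P|\ge E\). There are \(\tau\le CT\log|P|\) and \(q\in C_c^\infty(0,\tau)\), with \(|q^{(k)}|\le C_kT^{-2}\), such that \(P\) is the time-\(\tau\) map of \(\dot x=\mu y\), \(\dot y=-q(s)x\). The constants are absolute.
\end{lemma}

\begin{proof}
In the variables \(\bar x=x/(\mu T)\), \(\bar s=s/T\), the system is \(\bar x'=y\), \(y'=-\bar q\bar x\), with \(\bar q=\mu T^2q\). The required matrix has norm between \(|P|/T\) and \(T|P|\). Let \(\bar q\) take the values \(0,1,-1,1,0\) in turn, with fixed smooth transitions, holding the three middle values for times \(\theta_1,\tau',\theta_2\). The resulting map is
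\[
 P_4\,O_{\theta_2}\,(P_3H_{\tau'}P_2)\,O_{\theta_1}P_1,
\]
where the \(P_i\) are fixed, \(O_\theta\) is a rotation by \(\theta\), and \(H_{\tau'}\) is symmetric with norm \(e^{\tau'}\). The norm of \(P_3H_{\tau'}P_2\) is continuous in \(\tau'\) and comparable to \(e^{\tau'}\). By the singular value decomposition, every matrix of sufficiently large norm is obtained, with \(\theta_i\in[0,2\pi]\).
\end{proof}

\section{Amplification of the eccentricity}\label{secamplify}

We first describe the cross-section to be created. Set \(\alpha'=\alpha(1-E^{-1})\).

\begin{lemma}\label{chain}
There is a function \(W_\theta(y,z)\), smooth in \((\theta,y,z)\in[0,1]\times\R^2\), supported in the unit disc, with tame derivatives of each order, such that \(W_0=0\) and
\begin{equation}\label{chainbounds}
 I+D^2W_\theta\ge\frac1{2E},\qquad
 \bigl|\det(I+D^2W_\theta)-1\bigr|\le\alpha\Bigl(1-\frac1{2E}\Bigr).
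\end{equation}
Moreover, for some \(r\) with \(1/r\) tame,
\begin{equation}\label{core}
 \Sc_{r,E}\bigl(\tfrac12|X|^2+W_1\bigr)=\Sigma_{\alpha',E^{-2j_0}}\qquad\text{on }B_{3E^2},
\end{equation}
and this ball corresponds to a subset of \(B_{1/2}\).
\end{lemma}

\begin{proof}
Write \(E=\lambda^N\), \(X'=(y,z)\) and \(\delta=E^{-2j_0-2}/12\). Let
\begin{gather*}
 L_\theta=\tfrac14\diag(\lambda^{-\theta/2},\lambda^{\theta/2}),\qquad
 H_\theta=\tfrac12\chi(|X'|)\bigl((\lambda^\theta-1)y^2+(\lambda^{-\theta}-1)z^2\bigr),\\
 S=\alpha'\delta^2\varphi(y/\delta)\chi(2z),\qquad
 W_\theta=\sum_{k=0}^{N-1}16^{-k}H_\theta\circ L_\theta^{-k}+\theta\,16^{-N}S\circ L_\theta^{-N}.
\end{gather*}
The derivatives are tame because \(4^N\) is. On the disc \(B_{1/2}\), which contains \(L_\theta B_1\), we have
\[
 \tfrac12|X'|^2+H_\theta=\tfrac1{16}\cdot\tfrac12|L_\theta^{-1}X'|^2 .
\]
By induction, \(16^k(\frac12|X'|^2+W_\theta)\circ L_\theta^k\) equals \(\frac12|X'|^2+H_\theta\) on \(B_1\setminus L_\theta B_1\) if \(k<N\), and \(\frac12|X'|^2+\theta S\) on \(B_1\) if \(k=N\). This rescaling preserves Hessian determinants. In the first case the Hessian is \(I+O(\lambda-1)\), and we choose \(\lambda\) so that the determinant is within \(\alpha_0/4\) of one. In the second case the determinant is within \(\alpha'+C\delta^2\) of one. This proves \eqref{chainbounds}. Finally, \eqref{core} holds with \(r=4^{-N}/(12E^2)\).
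\end{proof}

The next proposition is the main step of the construction.

\begin{proposition}\label{amplify}
There is an integer \(j_1\ge2j_0\), depending only on \(\varepsilon\), such that some move with data \((E,\alpha,E^{-j_1})\) ends at \((E^2,\alpha',E^{-2j_0})\).
\end{proposition}

\begin{proof}
By \eqref{chainbounds}, the function
\[
 \xi_0=-\arcsin\frac{\det(I+D^2W_1)-1}{\alpha}
\]
is smooth, is supported in the unit disc, and has tame derivatives. Since \(\varphi''=\sin\) on \([-2,2]\),
\begin{equation}\label{xizero}
 1+\alpha\varphi''(-\xi_0)=\det(I+D^2W_1).
\end{equation}
Let \(\Gamma\) be a power of \(E\), with exponent depending only on \(\varepsilon\), so large that \(E\) and the \(C^{10}\) norms of \(W\) and \(\xi_0\) are at most \(\Gamma^\eta\). In this proof \(f\lesssim g\) means \(f\le\Gamma^{C\eta}g\), and all exponents \(C\) are absolute. Finitely many such bounds occur, and \(\eta\) is chosen so that \(C\eta\le1/100\) in all of them. In particular \(f\lesssim\Gamma^{-1/15}\) implies \(f\le E^{-2}\). Put
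\[
 \ell=\Gamma^{1/10},\qquad
 \Xi(c,z)=\chi(c/\ell)\int_{-\infty}^c\xi_0(c',z)\dd c',\qquad \xi=\partial_c\Xi .
\]
Both \(\Xi\) and \(\xi\) are supported in \(\{|c|\le\ell,\ |z|\le1\}\). We have \(|\xi-\xi_0|\le C/\ell\), and \(\xi=\xi_0\) for \(|c|\le\ell/2\).

\smallskip
\noindent\emph{Step 1: the linear flow.}
We apply Lemma~\ref{sheet} with \(w=E^{-j_1}\) and
\[
 K=\chi(|X|)\bigl(\tfrac12q(s)x^2+d(s)xz\bigr).
\]
Near the origin the flow is \(\dot x=\mu y\), \(\dot y=-qx-dz\). A linear function \(l=l_xx+l_yy+l_zz\) is transported by it if
\[
 \dot l_x=q\,l_y,\qquad \dot l_y=-\mu l_x,\qquad \dot l_z=d\,l_y .
\]
We choose times \(1=s_0<s_1<\dots<s_6\) and controls \(q,d\), supported in \([s_0,s_6]\), so that two transported linear functions \(a,c\) take the following values:
\[
\begin{array}{c|c|c}
 \text{time}&a&c\\ \hline
 s_0&\Gamma^2y&\\
 s_1&\Gamma^2y+\Gamma z&\\
 s_2&y+\Gamma z&\\
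 s_3&y+\Gamma z&\Gamma^{-1}x\\
 s_4&\Gamma^2y+\Gamma z&\Gamma^{-3}x\\
 s_5&\Gamma^2y+\ell^{-1}z&\Gamma^{-3}(x-\mu y)+\gamma z\\
 s_6&-\Gamma^{-1}x+\ell^{-1}z&y+\gamma z
\end{array}
\]
The intervals \([s_0,s_1]\), \([s_2,s_3]\) and \([s_4,s_5]\) have length one. On them \(q=0\), and \(d\) is a multiple of a translate of \(\vartheta'\), with integral \(\Gamma^{-1}\), \(0\) and \((\ell^{-1}-\Gamma)\Gamma^{-2}\) respectively. This determines \(\gamma\), and \(|\gamma|\le\Gamma^{-4}\). On the other three intervals \(d=0\), and \(q\) is given by Lemma~\ref{control} for matrices of norm between \(\Gamma^2\) and \(2\Gamma^3\). Thus \(s_6\le CT\log\Gamma\), and Lemma~\ref{sheet} applies with \(\Theta=\Gamma^C\) if \(j_1\) is large. For all \(s\ge s_3\),
\begin{equation}\label{labels}
 \{a,c\}=\Gamma^{-1},\qquad a_z\ge\ell^{-1},\qquad |c_z|\le1 .
\end{equation}

From now on we work in the coordinates given by \(\Sc_{\Gamma^2w,1}\), which does not change the residual. Let \(R=\Gamma^C\) be a large radius, fixed in Step~4. If \(j_1\) is large enough, all trajectories that meet \(B_{2R}\) stay in the region where \(K\) is quadratic. Then \(A/w=a\) on \(B_{2R}\), and there the move \eqref{ansatz} equals
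\[
 \bar\psi=\tfrac12QX\cdot X+\alpha m\varphi(a),\qquad m=(Q^{-1}Da\cdot Da)^{-1}.
\]
Here \(Q=I+O(T^{-2})\) and \(m\) depend on \(s\) only. We use this formula to define \(\bar\psi\) on all of \(\R^3\). We shall modify the move only in \(B_R\) and for \(s\ge s_2\).

\smallskip
\noindent\emph{Step 2: writing the pattern.}
For \(s_2\le s\le s_3\) we have \(Q=I\), \(a=y+\Gamma z\), \(c=\Gamma^{-1}(x-\mu(s-s_3)y)\) and \(m=(1+\Gamma^2)^{-1}\). With \(\theta=\vartheta(s-s_2)\), set
\begin{gather*}
 \tilde a=a-\theta\,\xi(c,z),\qquad
 \tilde K=-\Gamma\dot\theta\;\Xi(c,-y/\Gamma)\,\chi(z/\Gamma),\\
 \psi=\tfrac12|X|^2+\tilde K+\alpha m\varphi(\tilde a).
\end{gather*}
This agrees with \(\bar\psi\) for \(|X|\ge C\Gamma\ell\). Each spatial derivative of \(\tilde K\) gains a factor \(\Gamma^{-1}\), and \(|D\tilde a-\Gamma e_3|\lesssim1\). Hence \(|D^2\psi-I-\alpha\varphi''(\tilde a)e_3\otimes e_3|\lesssim\Gamma^{-1}\), and
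\begin{equation}\label{written}
 \rho=1+\alpha\varphi''(\tilde a)+\Gamma^{-1}e(s,a,c,z,y/\Gamma),\qquad \|e\|_{C^5}\lesssim1 .
\end{equation}
Let \(\mathcal D=\partial_s+\{\frac\mu2y^2+\tilde K+\alpha m\varphi(\tilde a),\cdot\}\), so that \(\Res_E[\psi]=\mathcal D\rho\). Direct computation gives \(\mathcal Dz=0\) and
\[
 \bigl|\mathcal Da-\dot\theta\,\xi(c,-y/\Gamma)\chi(z/\Gamma)\bigr|
 +|\mathcal Dc|+|\mathcal D(y/\Gamma)|\lesssim\Gamma^{-1}.
\]
On the support of \(\varphi(\tilde a)\) we have \(|a|\le C\), so \(-y/\Gamma=z+O(\Gamma^{-1})\). Therefore \(|\mathcal D\tilde a|\lesssim\Gamma^{-1}\) there, and \(|\Res_E[\psi]|\lesssim\Gamma^{-1}\) everywhere.

At time \(s_3\) we have \(\tilde K=0\) and \(y/\Gamma=a/\Gamma-z\). So the density is \(1+\alpha\varphi''(a)+G(a,c,z)\), for a function \(G\) with
\begin{equation}\label{G}
 \spt G\subset\{|a|\le C,\ |c|\le\ell,\ |z|\le1\},\qquad
 \bigl\|G-\alpha\varphi''(a-\xi)+\alpha\varphi''(a)\bigr\|_{C^5}\lesssim\Gamma^{-1}.
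\end{equation}

\smallskip
\noindent\emph{Step 3: moving the pattern.}
For \(s\ge s_3\), let \(v(s,\cdot)\) be the decaying solution of
\begin{equation}\label{implicit}
 \det D^2(\bar\psi+v)=\det Q\,\bigl(1+\alpha\varphi''(a)+G(a,c,z)\bigr)=:\hat\rho .
\end{equation}
To see that Proposition~\ref{elliptic} applies, let \(\nu=\sqrt m\,Q^{-1/2}Da\), a unit vector. Let \(O(s)\) be rotations with \(Oe_2=\nu\) and angular velocity \(\nu\times\dot\nu\), and put \(M=\sqrt m\,Q^{-1/2}O\). Then \(\bar\psi\circ M=m\Sigma_{\alpha,1}\), and
\[
 v\circ M=m\,v[g],\qquad g=G(a,c,z)\circ M .
\]
The matrices \(M\), \(M^{-1}\), \(\dot M\) are bounded by \(\Gamma^C\). Moreover \(g\in\mathcal G_\Lambda\) and \(\|\partial_sg\|_{C^4}\le\Lambda\), with \(\Lambda=\Gamma^C\). The estimates \eqref{supbound} and \eqref{oscbound} are invariant under dilations, so they can be used directly in the variable \(X\).

Define
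\[
 \psi=\bar\psi+\chi(|X|/R)\,v\qquad\text{in }B_{2R},\quad s\ge s_3 .
\]
By uniqueness, this agrees at time \(s_3\) with the function of Step~2. By \eqref{decay}, it satisfies (c) in Definition~\ref{defmove}.

We estimate the residual in \(B_{R/2}\). Let \(\partial_a,\partial_c,\partial_\zeta\) be the derivatives in the coordinates \((a,c,\zeta)\), where \(\zeta=z\). These coordinates are transported by the linear flow, so \eqref{labels} gives
\begin{equation}\label{resinner}
 \Res_E[\psi]=\hat\rho\,\partial_s\log\det Q
 +\Gamma^{-1}\Bigl(\bigl(\alpha m\varphi'(a)+\partial_av\bigr)\partial_c\hat\rho-\partial_cv\,\partial_a\hat\rho\Bigr).
\end{equation}
The first term is \(O(T^{-2})\). We have \(|\partial_a\hat\rho|+|\partial_c\hat\rho|\lesssim1\), and \(m\le2\ell^2\) by \eqref{labels}.

At every time, the support of \(G(a,c,z)\) has volume at most \(C\Gamma\ell\). A translation in \(c\) or \(\zeta\) changes \(\bar\psi\) only by an affine function. By uniqueness, it carries \(v\) to the solution for the translated \(G\). Applying \eqref{supbound} to the pair \((0,G)\), and then to \(G\) and its translates, we find
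\begin{equation}\label{key}
 |v|+|\partial_cv|+|\partial_\zeta v|\lesssim(\Gamma\ell)^{2/3}=\Gamma^{11/15}.
\end{equation}
Since \(D^2v\ge-2I\), we also have \(|Dv|\le C\|v\|_\infty^{1/2}\). The identity
\[
 e_3\cdot Dv=a_z\,\partial_av+c_z\,\partial_cv+\partial_\zeta v
\]
and \eqref{labels} now give \(|\partial_av|\lesssim\ell\,\Gamma^{11/15}=\Gamma^{5/6}\). Hence the second term in \eqref{resinner} is \(\lesssim\Gamma^{-1/6}\).

\smallskip
\noindent\emph{Step 4: the cutoff.}
Take \(R\) so large that \(G(a,c,z)\) vanishes outside \(B_{R/4}\) at all times, and consider \(R/2\le|X|\le R\). Write \(\chi_R=\chi(|X|/R)\) and \(\mathcal N(P)=\det(D^2\bar\psi+P)-\det D^2\bar\psi\). Since \(\mathcal N(D^2v)=0\) here,
\[
 \rho=\det D^2\bar\psi+e_R,\qquad
 e_R=\mathcal N\bigl(D^2(\chi_Rv)\bigr)-\chi_R\,\mathcal N(D^2v).
\]
Each term of \(e_R\) contains either two factors among \(v,Dv,D^2v\), or one such factor and a derivative of \(\chi_R\). Put
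\[
 \partial_s^*=\partial_s+(\dot MM^{-1}X)\cdot D .
\]
By \eqref{decay}, \(|D^kv|+|\partial_s^*D^kv|\le\Gamma^CR^{-3/4}\) for \(k\le3\). Consequently
\[
 |e_R|+|De_R|\le\Gamma^CR^{-3/2},\qquad |\partial_se_R|\le\Gamma^CR^{-1/2}.
\]
The velocity is at most \(\Gamma^CR\), and \(|\{\chi_Rv,\det D^2\bar\psi\}|\le\Gamma^CR^{-3/4}\). Since \(\Res_E[\bar\psi]=O(T^{-2})\), we get
\[
 |\Res_E[\psi]|\le CT^{-2}+\Gamma^CR^{-1/2}.
\]
The exponents do not depend on \(R\). We fix \(R\) as a power of \(\Gamma\) so large that the last term, and \(|D^2(\chi_Rv)|\) in this shell, are at most \(\Gamma^{-1}\). Then we fix \(j_1\) as required in Step~1. At this point \(\psi\), scaled back, is a move.

\smallskip
\noindent\emph{Step 5: the final state.}
For \(s_6\le s\le E\) we have \(Q=I\) and
\[
 a=-\Gamma^{-1}\bigl(x-\mu(s-s_6)y\bigr)+\ell^{-1}z,\qquad c=y+\gamma z .
\]
The pattern now lies in the tube \(\mathcal T=\{|x|\le C\Gamma,\ |y|\le2\ell,\ |z|\le1\}\). Define
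\[
 Z=\psi-\tfrac12|X|^2-W_1(y,z)-k(s),
\]
with \(k(s)\) chosen so that \(Z(s,0)=0\). We claim that
\begin{equation}\label{Zsmall}
 |Z|+|\partial_sZ|\lesssim\Gamma^{-1/15}\qquad\text{in }B_3 .
\end{equation}
In \(B_3\) we have \(|a|\le C/\ell\). Since \(\varphi(a)=O(a^3)\), the term \(\alpha m\varphi(a)\) and its time derivative are \(\lesssim\ell^{-1}\) there. It remains to consider \(v\).

Let \(v^*=W_{\theta}(y,z)\) with \(\theta=\chi(\ell x/\Gamma)\). On its support \(|a|\le C/\ell\), so
\[
 \bigl|D^2(\bar\psi+v^*)-\diag(1,I+D^2W_\theta)\bigr|\lesssim\ell^{-1}.
\]
By \eqref{chainbounds}, \(\bar\psi+v^*\) is convex, and its density differs from one by less than \(2\alpha_0\). Since \(v^*\) has compact support, it is the solution that Proposition~\ref{elliptic} assigns to this density. The difference \(h=\hat\rho-\det D^2(\bar\psi+v^*)\) is supported in \(\mathcal T\), and \(|h|\le1\). By \eqref{xizero} and \eqref{G}, \(|h|\lesssim\ell^{-1}\) where \(|x|\le\Gamma/(2\ell)\). Also \(|\mathcal T\cap B_\varrho|\le C\varrho\min\{\varrho,\ell\}\). Thus \eqref{oscbound} gives, with sums over dyadic \(\varrho\ge1\),
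\begin{align*}
 \osc_{B_3}(v-W_1)
 &\lesssim\sum_{\varrho}\frac{(\varrho\min\{\varrho,\ell\})^{2/3}}{\ell\varrho}
 +\sum_{\varrho\ge\Gamma/(C\ell)}\frac{(\varrho\ell)^{2/3}}{\varrho}\\
 &\lesssim\ell^{-2/3}+\ell\,\Gamma^{-1/3}\lesssim\Gamma^{-1/15}.
\end{align*}

For the time derivative, the formula for \(a\) shows that
\[
 \bigl|\nu\times\dot\nu+\mu\ell\Gamma^{-1}e_1\bigr|+|\dot m/m|\lesssim\ell^2\Gamma^{-2}.
\]
Since \(\dot MM^{-1}X=(\nu\times\dot\nu)\times X+\frac{\dot m}{2m}X\), it follows that \(|\dot MM^{-1}X|\lesssim\ell^2\Gamma^{-1}\) on \(\mathcal T\cup B_3\). Hence \(|\partial_s^*G(a,c,z)|\lesssim\ell^2\Gamma^{-1}\). Apply \eqref{supbound} to the functions \(g\) of Step~3 at two nearby times, and use the bounds for \(v\) and \(Dv\). This gives
\[
 |\partial_sv|\lesssim\ell^2\Gamma^{-1}\cdot\Gamma^{11/15}=\Gamma^{-1/15}\qquad\text{in }B_3,
\]
and \eqref{Zsmall} is proved.

In \(B_3\), the Hessian of \(\psi\) and its inverse are \(\lesssim1\) by \eqref{hessian}. By \eqref{xizero} and \eqref{G},
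\[
 \|\hat\rho-\det(I+D^2W_1)\|_{C^4(B_3)}+\|\partial_s\hat\rho\|_{C^4(B_3)}\lesssim\ell^{-1}.
\]
We apply Lemma~\ref{schauder} to the equation \eqref{difference} for \(Z\), and to the equation \(\cof D^2\psi:D^2\partial_sZ=\partial_s\hat\rho\). With \eqref{Zsmall} this yields
\[
 \|Z\|_{C^5(B_1)}+\|\partial_sZ\|_{C^5(B_1)}\lesssim\Gamma^{-1/15}.
\]
Finally, replace \(\psi\) by \(\psi-\vartheta(s-s_6)\chi(|X|)Z\). This changes the Hessian, the density and the residual by \(\lesssim\Gamma^{-1/15}\). In view of \eqref{chainbounds}, the result is still a move. For \(s\ge s_6+1\) it equals \(\frac12|X|^2+W_1+k(s)\) on \(B_{1/2}\). Since \(s_6+1\le\frac12E^{2/5}\), \eqref{core} shows that the move ends at \((E^2,\alpha',E^{-2j_0})\).
\end{proof}

\section{Finite time blow-up}\label{secproof}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Step 1: smoothing in time.}
Let \(\psi\) be a move, extended by \(\Sigma_{\alpha,w}\) to negative times, and let \(\psi^\tau\) be its mollification in \(s\) at scale \(\tau\). The residual is linear in \(\partial_sD^2\psi\), with coefficients that are Lipschitz in \(s\). By (a) and (c) in Definition~\ref{defmove},
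\[
 \Res_E[\psi^\tau]=(\Res_E[\psi])^\tau+O(\tau E^C)\qquad\text{for }s\le E/2 .
\]
Take \(\tau\) to be a sufficiently negative power of \(E\). Then \(\psi^\tau\) is smooth, \(D^2\psi^\tau>0\), \(|\det D^2\psi^\tau-1|\le3\alpha_0\le\varepsilon\), and
\begin{equation}\label{smoothmove}
 |\Res_E[\psi^\tau]|\le CE^{-2/3},\qquad \|\Res_E[\psi^\tau]\|_{C^1_{s,X}}\le E^C .
\end{equation}
It equals \(\Sigma_{\alpha,w}\) if \(s\le\frac12\) or \(|X|\ge2E\), and it has the same final state as \(\psi\) for \(E^{2/5}\le s\le E/2\). We smooth every move in this way.

\smallskip
\noindent\emph{Step 2: leaving the state of rest.}
Fix a large power \(E_0\) of \(\lambda\), and let \(W\) be given by Lemma~\ref{chain} for \(E=E_0\), \(\alpha=\alpha_0\). For \(L=E_0^C\) with \(C\) large, consider
\[
 \tfrac12|X|^2+W_\theta(y,z),\qquad \theta=\vartheta(t/L)\,\chi(2x/L).
\]
Its Hessian is \(\diag(1,I+D^2W_\theta)\) up to a tame multiple of \(1/L\). Every term of its residual \(\Res_1\) contains a derivative of \(\theta\). So it has positive Hessian, its density is within \(2\alpha_0\) of one, and its residual is at most \(E_0^{-1}\), with tame \(C^1\) norm.

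Let \(\psi^0\) be the image of this function under \(\Sc_{L,1}\). It is at rest if \(t=0\) or \(|X|\ge1\). By \eqref{core}, for some \(r_0\) with \(1/r_0\) tame, \(\Sc_{r_0,E_0}\psi^0\) is a flat sheet of thickness \(E_0^{-2j_0}\) on \(B_{3E_0}\), at all times corresponding to \(t\ge t_0:=L\).

\smallskip
\noindent\emph{Step 3: iteration.}
Put \(E_n=E_0^{2^n}\). In the \(n\)-th cycle we use Proposition~\ref{thinning} until the thickness is \(E_n^{-j_1}\), and then Proposition~\ref{amplify}. The cycle has at most \(j_1\) moves, and it ends with parameter \(E_{n+1}\) and thickness \(E_{n+1}^{-j_0}\). The amplitudes stay in \([\alpha_0/2,\alpha_0]\), because \(\sum_nE_n^{-1}\) is small.

Number the moves by \(i\ge0\). Let \(E^{(i)}\) be the parameter of the \(i\)-th move, and let \(r_i\) be the product of \(r_0\) and the factors \(r\) of the earlier moves. Since \(E_0E_1\cdots E_n\le E_n^2\),
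\begin{equation}\label{ri}
 1/r_i\le(E^{(i)})^C,
\end{equation}
with \(C\) depending only on \(\varepsilon\). Set
\[
 t_{i+1}=t_i+(E^{(i)})^{-1/10},\qquad t_*=\lim_{i\to\infty}t_i .
\]
If \(E_0\) is large, then \(t_*\le t_0+1\).

Suppose that \(\psi^i\) is defined on \([0,t_*]\times\R^3\). Suppose also that for \(t\ge t_i\), in the coordinates of \(\Sc_{r_i,E^{(i)}}\), it equals on \(B_{3E^{(i)}}\) the flat sheet from which the \(i\)-th move starts, plus a function of time. Define \(\psi^{i+1}\) by replacing this sheet with the move, where \(s=\sqrt{E^{(i)}}\,(t-t_i)\). Only times \(s\le\sqrt{E^{(i)}}\) are used, and \(t_{i+1}\) corresponds to \(s=(E^{(i)})^{2/5}\). So \(\psi^{i+1}\) is smooth and satisfies the same hypothesis with \(i+1\) in place of \(i\).

The \(i\)-th modification takes place after time \(t_i\), in nested sets that shrink to the origin. Hence \(\psi=\lim_i\psi^i\) is smooth away from \((t_*,0)\), and it satisfies (i).

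\smallskip
\noindent\emph{Step 4: the source.}
A flat sheet has zero residual. Therefore \(F=\Res_1[\psi]\) equals \(\Res_1[\psi^0]+\sum_iF_i\), where \(F_i\) is the rescaled residual of the \(i\)-th move. By \eqref{scaling}, \eqref{smoothmove} and \eqref{ri},
\[
 \|F_i\|_\infty\le C(E^{(i)})^{1/2-2/3}=C(E^{(i)})^{-1/6},\qquad
 \|F_i\|_{C^1([0,t_*]\times\R^3)}\le(E^{(i)})^C .
\]
The same bounds hold for \(\Res_1[\psi^0]\), with \(E_0\) in place of \(E^{(i)}\). By interpolation, there is \(\beta>0\), depending only on \(\varepsilon\), such that
\[
 \|F\|_{C^\beta([0,t_*]\times\R^3)}\le C\,j_1\sum_{n\ge0}E_n^{-1/12}.
\]
This is at most \(\varepsilon\) if \(E_0\) is large, which proves (ii).

\smallskip
\noindent\emph{Step 5: the singularity.}
Let \(\mathcal A_i\) be the set corresponding to \(B_{3E^{(i)}}\setminus B_{2E^{(i)}}\) in the coordinates of the \(i\)-th move. For \(t_i\le t\le t_*\), the potential on \(\mathcal A_i\) is a rescaled flat sheet, since neither this move nor any later one changes it there. Consequently
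\[
 \osc_{\mathcal A_i}\rho(t,\cdot)\ge\alpha_0,\qquad
 \psi_{yy}(t,\cdot)\ge\tfrac12E^{(i)}\quad\text{on }\mathcal A_i .
\]
The sets \(\mathcal A_i\) shrink to the origin, so \(\rho(t_*,\cdot)\) has no limit there. By \eqref{ri}, \(|\mathcal A_i|\ge(E^{(i)})^{-C}\). For \(p>C\) and \(t_i\le t\le t_*\) we obtain
\[
 \int_{B_1}|D^2\psi(t,\cdot)|^p\dd X\ge2^{-p}(E^{(i)})^{p-C},
\]
and the right-hand side tends to infinity with \(i\). This proves (iii).
\end{proof}

\end{document}
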